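\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\oGr}{\widetilde{\operatorname{Gr}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}

\newtheorem{fact}{Fact}[section]
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{proposition}[fact]{Proposition}
\newtheorem{corollary}[fact]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[fact]{Definition}
\newtheorem{remark}[fact]{Remark}
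\newenvironment{introresult}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\title{Halving and linear subspaces of real varieties of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use the halving isomorphism of Feh\'er and Matszangosz to find linear subspaces on real varieties of odd degree. For $k$ even, we prove that $r$ real forms of odd degree $d$ vanish on a common $k$-dimensional subspace whenever the dimension count allows $r+1$ forms to do so. We determine the asymptotic number of variables needed in Birch's theorem over $\R$ for every even $k$ as $d\to\infty$, and for cubic forms as $k\to\infty$. In both cases it is the same as over $\C$. Halving turns the problem into a question about the monomials of a product of linear forms. Our answer to this question also proves the list version of the 1-2-3 conjecture and, in characteristic zero, Kahn's permanent conjecture.
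\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Over $\C$, a dimension count decides whether polynomial equations are forced to vanish on a linear subspace. If every system of forms of degrees $d_1,\dots,d_r$ in $n$ variables vanishes on some $k$-dimensional subspace, then
\begin{equation}\label{eq:count}
k(n-k)\geq \sum_{j=1}^r\binom{d_j+k-1}{d_j},
\end{equation}
and for degrees at least 3 the converse also holds, see \cite{DM1}.

Over $\R$ condition \eqref{eq:count} is still necessary, since the real systems are Zariski dense among the complex ones. A form of even degree may have no nontrivial real zero. For odd degrees, however, Birch \cite{Birch} proved that a real subspace exists if $n$ is large enough. For $d$ odd, let $n(d,k)$ be the least $n$ such that every real form of degree $d$ in $n$ variables vanishes on a $k$-dimensional real subspace.

\begin{problem}\label{prob:main}
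How large is $n(d,k)$? Is it asymptotic to the lower bound $k+\frac1k\binom{d+k-1}{d}$ given by \eqref{eq:count}?
\end{problem}

Explicit upper bounds were given by Aron and H\'ajek \cite{AH}. Dol'nikov and Karasev \cite{DK} proved $n(d,k)\leq k+\binom{d+k-1}{d}$, which is about $k$ times the lower bound. Debarre and Manivel \cite{DM2} approached the problem through the parity of the number of complex solutions. Parity arguments are most effective when $k$ is a power of 2, and we claim nothing new for these $k$. Already for $k=6$ the top Stiefel--Whitney class is too weak to answer Problem \ref{prob:main} (Remark \ref{rmk:mod2}).

The rational Euler class carries more information. It was used for $k=2$ in \cite{FK1}, \cite{OT} and for $k=4$ by Finashin and Kharlamov \cite{FK2}. Take their example of a cubic form on $\R^9$ with $k=4$, where \eqref{eq:count} is an equality. The Euler class of $\Sym^3S^*$ is, up to sign, $e(S)$ times the symmetric polynomial
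\[ 9y_1y_2(4y_1-y_2)(4y_2-y_1)=189\,s_{(2,2)}-36\,s_{(3,1)} \]
in the Pontryagin roots of the tautological bundle $S$. Feh\'er and Matszangosz \cite{FM} showed that even real Grassmannians are \emph{circle spaces}: a circle action induces a degree halving isomorphism onto the cohomology of the fixed complex Grassmannian. Hence this polynomial can be evaluated on $\Gr_2(\C^4)$, where $s_{(3,1)}$ is zero and $s_{(2,2)}$ is the class of a point. So the Euler class is nonzero, and a real subspace exists.

Halving applies in the same way for every even $k$. The difficulty is that the Schur coefficients have both signs, so the positivity which settles the complex problem is lost. We show that the relevant coefficients cannot all cancel once \eqref{eq:count} holds with a little room:

\begin{introresult}{Theorem \ref{thm:main}}
Let $k$ be even, let $d_1,\dots,d_r$ be odd, and let $d=\max d_j\geq3$. If
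\[ k(n-k)\geq \sum_{j=1}^r\binom{d_j+k-1}{d_j}+\min\left\{\binom{d+k-1}{d},\,(2d+1)^{k/2}\right\},\]
then any real forms of degrees $d_1,\dots,d_r$ in $n$ variables vanish on a common $k$-dimensional real subspace.
\end{introresult}

Thus passing from $\C$ to $\R$ costs at most one equation, whatever the number of equations is. For a single form, Problem \ref{prob:main} has a positive answer in the following two cases:

\begin{introresult}{Corollary \ref{cor:asymptotic}}
For every even $k\geq4$, as $d\to\infty$ through odd values,
\[ n(d,k)=\frac1k\binom{d+k-1}{d}+O(d^{k/2}).\]
\end{introresult}

\begin{introresult}{Theorem \ref{thm:cubic}}
As $k\to\infty$, we have $n(3,k)=(1+o(1))k^2/6$.
\end{introresult}

Two cases of Problem \ref{prob:main} remain open. For fixed $d\geq5$ and $k\to\infty$ we determine $n(d,k)$ only up to a factor $2+o(1)$. For odd $k$ we only have $n(d,k)\leq n(d,k+1)$, which is not enough when $k$ is fixed and $d\to\infty$.

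The tool behind Theorem \ref{thm:main} is a nonvanishing theorem for arbitrary products of linear forms (Theorem \ref{thm:nonvanishing}). It proves a conjecture of Anholcer et al.\ \cite{An} in characteristic zero. It also has consequences which do not involve halving, for example the list 1-2-3 conjecture of Bartnicki, Grytczuk and Niwczyk \cite{BGN}:

\begin{introresult}{Corollary \ref{cor:123}}
Give each edge of a finite simple graph without isolated edges a list of three real numbers. Then weights can be chosen from the lists so that adjacent vertices have different sums of incident weights.
\end{introresult}

\textbf{Structure of the paper.} In Section \ref{sec:halving} we use halving to reduce the existence of a real subspace to the existence of a monomial with small exponents in an explicit polynomial.

Section \ref{sec:linear} is devoted to the nonvanishing theorem. Its proof uses logarithmic forms on a hyperplane arrangement. In Section \ref{sec:subspaces} we combine the two to prove Theorem \ref{thm:main}.

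In Section \ref{sec:cubic} we treat cubic forms, where we find the monomial by maximizing the polynomial on the unit torus. The combinatorial applications are given in Section \ref{sec:further}.

\section{Halving the Euler class}\label{sec:halving}

In this section we translate the problem into a statement about polynomials. We fix $k=2m$ and odd degrees $d_1,\dots,d_r$ with $d=\max d_j\geq3$, and we put
\[ D=\sum_{j=1}^r\binom{d_j+k-1}{d_j}.\]
Cohomology is taken with rational coefficients.

\subsection{Preliminaries}
Let $\oGr_k(\R^n)$ be the Grassmannian of oriented subspaces, with tautological bundle $S$. A system of forms defines a section of the rank $D$ bundle
\[ E=\bigoplus_{j=1}^r\Sym^{d_j}S^*,\]
and the zeros of this section are the subspaces on which the forms vanish. The bundle $E$ is orientable, since $\SO(k)$ is connected. So it is enough to show that $e(E)\neq0$. We use the following special case of \cite[Theorem 5.2 and Corollary 5.5]{FM}.

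\begin{theorem}[Halving]\label{thm:halving}
Let $\U(1)$ act on $\Gr_{2m}(\R^{2s})$ through $\R^{2s}=\C^s$. The fixed point set is $\Gr_m(\C^s)$, and there is a degree halving ring isomorphism
\[\kappa:H^{2*}(\Gr_{2m}(\R^{2s}))\to H^*(\Gr_m(\C^s))\]
with $\kappa\, p_j(S)=2^jc_j(S)$.
\end{theorem}

Write a homogeneous symmetric polynomial $G(y_1,\dots,y_m)$ in the elementary symmetric polynomials. We denote by $G(p)$ and $G(c)$ the classes obtained by substituting the Pontryagin and the Chern classes of $S$. By the theorem, $G(p)\neq0$ on $\Gr_{2m}(\R^{2s})$ if and only if $G(c)\neq0$ on $\Gr_m(\C^s)$.

\subsection{The weight polynomial}
The following expression for the Euler class is also the starting point of \cite{FK2}. For $a\in\N^m$ write $|a|=\sum a_i$, and for $w\in\Z^m$ write $w\cdot x=\sum w_ix_i$.

\begin{definition}\label{def:weight}
The \emph{weight polynomial} is
\[ F(x_1,\dots,x_m)=\prod_{j=1}^r\ \prod_{\substack{a,b\in\N^m,\ |a|>|b|\\ |a|+|b|=d_j}}(a-b)\cdot x.\]
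It is symmetric, of degree $D/2$.
\end{definition}

\begin{lemma}\label{lemma:euler}
There are $\ep\in\{0,1\}$ and a symmetric polynomial $G$ of positive degree such that
\[F=(x_1\cdots x_m)^\ep\, G(x_1^2,\dots,x_m^2),\qquad e(E)=\pm e(S)^\ep\, G(p).\]
\end{lemma}
\begin{proof}
Let the maximal torus of $\SO(2m)$ act on $\R^{2m}=\C^m$. The complex valued forms of degree $d_j$ have a basis of weight vectors $z^a\bar z^b$ with $|a|+|b|=d_j$, and conjugation exchanges $a$ and $b$. Since $d_j$ is odd, $|a|\neq|b|$. Hence the real forms are the sum of the characters $a-b$ with $|a|>|b|$, regarded as a real representation. So the universal Euler class restricts to $\pm F$ on the maximal torus.

Replacing $x_i$ by $-x_i$ permutes the factors of $F$ up to sign. Therefore $F$ is even or odd in $x_i$, and by symmetry the parity does not depend on $i$. This gives $\ep$ and $G$, and $\deg G>0$ because $d\geq3$. Finally, restriction to the maximal torus is injective. It maps $e(S)$ to $x_1\cdots x_m$ and the Pontryagin classes to the elementary symmetric polynomials of the $x_i^2$.
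\end{proof}

\subsection{A criterion}
We say that a polynomial \emph{contains} a monomial if the coefficient of that monomial is nonzero.

\begin{proposition}\label{prop:criterion}
Suppose that
\begin{equation}\label{eq:P}
P=F\cdot\prod_{i<j}(x_i^2-x_j^2)
\end{equation}
contains a monomial in which every exponent is at most $n-2$. Then any real forms of degrees $d_1,\dots,d_r$ in $n$ variables vanish on a common $k$-dimensional real subspace.
\end{proposition}
\begin{proof}
Expand $G=\sum g_\lambda s_\lambda$ in Schur polynomials. The monomials of $s_\lambda\prod_{i<j}(y_i-y_j)$ are those whose exponents are a permutation of $(\lambda_i+m-i)_i$. So there is a partition $\lambda$ with $g_\lambda\neq0$ and
\[2(\lambda_1+m-1)+\ep\leq n-2.\]
Put $s=\lfloor(n-\ep)/2\rfloor$. Then $0<\lambda_1\leq s-m$. On $\Gr_m(\C^s)$ the classes $s_\mu(c)$ with $\mu_1\leq s-m$ form a basis and the others vanish, so $G(c)\neq0$. By Poincar\'e duality there is a homogeneous symmetric $G'$ such that $(GG')(c)$ is a nonzero class of top degree.

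By Theorem \ref{thm:halving}, $(GG')(p)$ is a nonzero class on $\Gr_{2m}(\R^{2s})$. Its degree $4m(s-m)$ is the dimension of this manifold. The pull-back to the double cover is injective, and the double cover is closed, connected and orientable. Hence
\[\int_{\oGr_k(\R^{2s})}G(p)G'(p)\neq0.\]
If $\ep=0$, this shows that $e(E)\neq0$ on $\oGr_k(\R^{2s})$. If $\ep=1$, note that $\oGr_k(\R^{2s})\subset\oGr_k(\R^{2s+1})$ is the transversal zero set of a section of $S^*$. So the integral equals $\pm\int e(E)G'(p)$ over $\oGr_k(\R^{2s+1})$. In both cases $e(E)\neq0$ on $\oGr_k(\R^{2s+\ep})$, and $2s+\ep\leq n$.
\end{proof}

\section{Products of linear forms}\label{sec:linear}

In this section $P$ is an arbitrary product of nonzero linear forms in $x_1,\dots,x_m$. A linear form is \emph{supported on} a set $J$ of variables if it involves no other variable. Factors are counted with multiplicity.

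\begin{theorem}[Nonvanishing theorem]\label{thm:nonvanishing}
Let $P$ be a product of linear forms over a field of characteristic zero. Let $\ell_1,\dots,\ell_N$ be the distinct linear factors of $P$, up to scalars, which involve at least two variables, and put $Q=P\ell_1\cdots\ell_N$. Let $M\in\N$, and assume that for every set $J$ of variables at most $M|J|$ linear factors of $Q$ are supported on $J$. Then $P$ contains a monomial in which every exponent is at most $M$.
\end{theorem}

The coefficients generate a field which embeds in $\C$, so we work over $\C$. The case $m=1$ is trivial, and we assume $m\geq2$. The idea is to read a coefficient as an integral over a torus, and to show that logarithmic forms already detect this torus.

\subsection{Logarithmic forms}
Let $\mathcal A=\{x_1,\dots,x_m,\ell_1,\dots,\ell_N\}$. A \emph{flat} is a nonempty intersection of some of the corresponding hyperplanes in $\PP^{m-1}$. Let $\pi:Y\to\PP^{m-1}$ be obtained by blowing up the flats in increasing order of dimension. The preimage $B$ of the hyperplanes is a simple normal crossing divisor, with one component $B_Z$ for each flat $Z$, and $\pi(B_Z)=Z$. The order of a rational function along $B_Z$ is its multiplicity at the generic point of $Z$. For a rational form of top degree one has to add $\codim Z-1$.

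We use analytic sheaves, and we put
\[\Omega=\sum_i(-1)^{i-1}x_i\,dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_m.\]
The next lemma is taken from the work of Esnault, Schechtman and Viehweg \cite{ESV}. We recall how it is deduced.

\begin{lemma}\label{lemma:ESV}
We have $H^q(Y,\Omega_Y^p(\log B))=0$ for all $q>0$ and all $p$. The space $H^0(Y,\Omega_Y^{m-1}(\log B))$ is spanned by the forms $\Omega/\prod_{\ell\in I}\ell$, where $I\subset\mathcal A$ is a basis of the space of linear forms.
\end{lemma}
\begin{proof}
By Deligne \cite{Deligne}, the spectral sequence from $H^q(Y,\Omega_Y^p(\log B))$ to $H^{p+q}(Y\setminus B;\C)$ degenerates at $E_1$. By Brieskorn \cite{Brieskorn}, the cohomology of $Y\setminus B$ is spanned by wedge products of the forms $d\log(\ell/x_1)$ with $\ell\in\mathcal A$. These are global logarithmic forms. So they span the terms with $q=0$, and the other terms vanish. A nonzero wedge product of $m-1$ of them is a multiple of one of the forms in the statement.
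\end{proof}

For a family of integers $a=(a_Z)$ consider the following subcomplex of the meromorphic de Rham complex:
\[ K(a)=\Omega_Y^\bullet(\log B)\Big(-\sum_Za_ZB_Z\Big).\]
Define $a^+$ by $a_Z^+=\min(a_Z,1)$.

\begin{lemma}\label{lemma:qiso}
The inclusion $K(a)\subset K(a^+)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
The stalks agree at the points which lie on no $B_Z$ with $a_Z>0$. At any other point choose local coordinates adapted to $B$, such that $t_1=0$ is a component with $a_Z>0$. A germ of either complex is a series $\sum_{j\geq1}t_1^j\omega_j$, where $\omega_j$ is built from $dt_1/t_1$ and from forms in the other coordinates. Contraction with $t_1\partial/\partial t_1$ preserves both complexes. The Lie derivative along this vector field multiplies the $j$-th term by $j$, so it is an automorphism of both stalks. By Cartan's formula it is null-homotopic. Hence both stalks are acyclic.
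\end{proof}

\subsection{The proof of the nonvanishing theorem}
\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
By Hall's theorem we can assign to each linear factor of $Q$ a variable which occurs in it, so that $x_i$ is used $\beta_i\leq M$ times. Then $\Psi=Q/x^\beta$ is a rational function on $\PP^{m-1}$. Its order along $B_Z$ is
\[ a_Z=\#\{\text{factors of $Q$ vanishing on $Z$}\}-\sum_{i:\ x_i|_Z=0}\beta_i.\]
Let $T\subset\PP^{m-1}$ be the torus $x_1\cdots x_m\neq0$. We need two properties of these orders.
\begin{itemize}
\item[(a)] If $Z$ is a coordinate subspace, then $a_Z\leq0$. Indeed, a factor which vanishes on $Z$ is assigned to a variable which vanishes on $Z$.
\item[(b)] If $Z$ meets $T$, then $a_Z>0$. Indeed, some $\ell_j$ vanishes on $Z$ and no $x_i$ does.
\end{itemize}

Let $\eta=\Omega/(x_1\cdots x_m)$ be the invariant form of $T$. As a section of $\Omega_Y^{m-1}(\log B)$, its order along $B_Z$ is
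\[\codim Z-\#\{i:x_i|_Z=0\}.\]
This is $0$ if $Z$ is a coordinate subspace and at least $1$ otherwise. By (a) it is always at least $a_Z^+$. So $\eta$ is a global section of $K^{m-1}(a^+)$, and by Lemma \ref{lemma:qiso} it defines a class in
\[\mathbb H^{m-1}(Y,K(a^+))=\mathbb H^{m-1}(Y,K(a)).\]
The sheaves $K^p(a)=\Psi\cdot\Omega_Y^p(\log B)$ have no higher cohomology by Lemma \ref{lemma:ESV}. Therefore this class is represented by $\Psi\omega$ for some $\omega\in H^0(Y,\Omega_Y^{m-1}(\log B))$.

Again by Lemma \ref{lemma:ESV}, $\omega/\eta$ is a linear combination of the functions $x_1\cdots x_m/\prod_{\ell\in I}\ell$. Each of these becomes a polynomial when multiplied by $\ell_1\cdots\ell_N$. Hence
\[ \Psi\omega=\frac{PR}{x^\beta}\,\eta\]
for some polynomial $R$. In particular $\Psi\omega$ is holomorphic on $T$.

Now restrict to $Y^0=\pi^{-1}(T)$. By (b), $K(a^+)|_{Y^0}$ is a subcomplex of the holomorphic de Rham complex of $Y^0$. So $\eta$ and $\Psi\omega$ have the same class in $H^{m-1}(Y^0;\C)$. The map $Y^0\to T$ is proper of degree one, so it is injective on cohomology, and the two forms have the same class on $T$. Integrating over the compact torus in $T$, we find that the coefficient of $x^\beta$ in $PR$ is 1. Therefore $P$ contains a monomial which divides $x^\beta$.
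\end{proof}

\begin{remark}
The extra factors in $Q$ cannot be omitted. For $P=\prod_{i<j}(x_i-x_j)$ the theorem applies with $M=m-1$, and every monomial of $P$ has an exponent equal to $m-1$. On the other hand, each factor is added only once, whatever its multiplicity in $P$. This is why the error terms below are small.
\end{remark}

\section{Real subspaces}\label{sec:subspaces}

We return to the notation of Section \ref{sec:halving}.

\begin{theorem}\label{thm:main}
Let $k$ be even, let $d_1,\dots,d_r$ be odd, and let $d=\max d_j\geq3$. If
\[ k(n-k)\geq \sum_{j=1}^r\binom{d_j+k-1}{d_j}+\min\left\{\binom{d+k-1}{d},\,(2d+1)^{k/2}\right\},\]
then any real forms of degrees $d_1,\dots,d_r$ in $n$ variables vanish on a common $k$-dimensional real subspace.
\end{theorem}
\begin{proof}
Let $W$ be the number of vectors $w\in\Z^m$ for which $\sum|w_i|$ is odd and at most $d$. Clearly $W\leq(2d+1)^m$. Each such $w$ can be written as $a-b$ with $a,b\in\N^m$ and $|a|+|b|=d$, so also $W\leq\binom{d+k-1}{d}$. Thus $D+W\leq2m(n-2m)$.

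We apply Theorem \ref{thm:nonvanishing} to the polynomial \eqref{eq:P}, which has degree $D/2+m(m-1)$. Its linear factors are the $m(m-1)$ forms $x_i\pm x_j$, and forms $w\cdot x$ with $w$ as above. Since $w$ and $-w$ give proportional forms,
\[ \deg Q\leq\frac{D+W}{2}+2m(m-1)\leq m(n-2).\]

The factors of $Q$ are permuted, up to scalars, by the permutations of the variables. So the number of factors supported on $J$ depends only on $|J|$. A given factor is supported on a random set of $j$ variables with probability at most $j/m$. Hence at most $|J|\deg Q/m\leq(n-2)|J|$ factors are supported on $J$. By Theorem \ref{thm:nonvanishing}, $P$ contains a monomial with all exponents at most $n-2$, and Proposition \ref{prop:criterion} applies.
\end{proof}

The next two corollaries follow by comparing Theorem \ref{thm:main} with the necessary condition \eqref{eq:count}.

\begin{corollary}\label{cor:oneequation}
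Let $k\leq n$ be even, let $d\geq3$ be odd, and put
\[r_0=\left\lfloor k(n-k)\Big/\binom{d+k-1}{d}\right\rfloor.\]
The largest $r$ such that any $r$ real forms of degree $d$ in $n$ variables vanish on a common $k$-dimensional real subspace is $r_0$ or $r_0-1$. Moreover,
\[ k+\frac1k\binom{d+k-1}{d}\leq n(d,k)\leq k+\left\lceil\frac2k\binom{d+k-1}{d}\right\rceil.\]
\end{corollary}

\begin{corollary}\label{cor:asymptotic}
For every even $k\geq4$, as $d\to\infty$ through odd values,
\[ n(d,k)=\frac1k\binom{d+k-1}{d}+O(d^{k/2}).\]
\end{corollary}

The main term here has order $d^{k-1}$. For $k=2$ the polynomial $P$ is a monomial, and Proposition \ref{prop:criterion} recovers the known fact that \eqref{eq:count} is sufficient.

\begin{remark}\label{rmk:mod2}\mbox{}
\begin{itemize}
\item[i)] Theorem \ref{thm:main} is a first order statement for each choice of the numerical data. So it holds over every real closed field.
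\item[ii)] Corollary \ref{cor:asymptotic} cannot be obtained from the top Stiefel--Whitney class. Let $k=6$, and pull this class back to the flag manifold, where $S$ splits into line bundles with classes $t_1,\dots,t_6$ and $t_i^n=0$. The pull-back is divisible by $L^b$, where $b=\binom{(d+5)/2}{5}$ and $L$ is the product of the 32 forms $v\cdot t$ with $v\in\F_2^6$ of odd weight. The vectors of even weight form a group, so $L$ is an additive polynomial in each $t_i$. Hence the exponents in a monomial of $L$ are powers of 2, and one of them is at least 8. The class therefore vanishes if $n\leq8q$, where $q$ is the largest power of 2 not exceeding $b$. Along an infinite sequence of degrees we have $q\sim b$, and then $8q\sim\frac14\binom{d+5}{5}$. The true value of $n(d,6)$ is asymptotic to $\frac16\binom{d+5}{5}$.
\end{itemize}
\end{remark}

\section{Cubic forms}\label{sec:cubic}

If $d$ is fixed and $k$ is large, most factors of $F$ are simple, and Theorem \ref{thm:nonvanishing} loses a factor 2. In this section we remove this loss for $d=3$.

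\begin{theorem}\label{thm:cubic}
As $k\to\infty$, we have $n(3,k)=(1+o(1))k^2/6$.
\end{theorem}

For one cubic form, the factors of $F$ are $x_i$ (with multiplicity $m$), $3x_i$, $2x_i\pm x_j$, and four forms $\pm x_i\pm x_j\pm x_l$ for each triple. With $y_i=x_i^2$, the polynomial \eqref{eq:P} is therefore $\pm3^m(x_1\cdots x_m)^{m+1}A_m(y)$, where
\begin{align*}
A_m&=\prod_{i<j}(y_i-y_j)\prod_{i\neq j}(4y_i-y_j)\prod_{i<j<l}H(y_i,y_j,y_l),\\
H(y_1,y_2,y_3)&=(y_1+y_2+y_3)^2-4(y_1y_2+y_1y_3+y_2y_3).
\end{align*}
The average exponent in $A_m$ is asymptotic to $m^2/3$. We will show that in the term with the largest coefficient no exponent is much larger than this.

\subsection{An extremal problem on the circle}
Put $h=\frac14\log3+\frac34\log5$. The proof of the next lemma is a three-point bound, in the spirit of \cite{BV}.

\begin{lemma}\label{lemma:extremal}
Let $\mu$ be a probability measure on the unit circle with $\int\log|H|\,d\mu^3\geq h$. Then $\mu=\frac12(\delta_a+\delta_{-a})$ for some $a$.
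\end{lemma}
\begin{proof}
For $y_1,y_2,y_3$ on the unit circle put $c_{ij}=\re(y_i\bar y_j)$ and
\[ v=|H|^2,\qquad\sigma=c_{12}+c_{13}+c_{23},\qquad\tau=c_{12}c_{13}+c_{12}c_{23}+c_{13}c_{23}.\]
Expanding, we find $|y_1+y_2+y_3|^2=3+2\sigma$ and
\begin{equation}\label{eq:identities}
v=9+4\sigma+4\sigma^2-16\tau=21-4\sigma-\prod_{i<j}|y_i-y_j|^2.
\end{equation}
In particular $-\frac32\leq\sigma\leq3$ and $v\leq27$. Let $b=\frac12\log\frac53-\frac15$, so that $b>\frac1{20}$. We claim that
\begin{equation}\label{eq:threepoint}
\log v+b\sigma+\tau/5\leq2h,
\end{equation}
and that the inequality is strict if the three points are distinct. By \eqref{eq:identities} the left hand side equals
\[\varphi(v,\sigma)=\log v-\frac v{80}+b\sigma+\frac{9+4\sigma+4\sigma^2}{80},\]
which is strictly increasing in $v$ for $v<80$. Moreover $\varphi(25,-1)=\varphi(9,3)=2h$.

First let $\sigma\geq-1$. By \eqref{eq:identities} we have $\varphi(v,\sigma)\leq\psi(\sigma)$, strictly for distinct points, where
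\[\psi(\sigma)=\varphi(21-4\sigma,\sigma)=\log(21-4\sigma)+b\sigma+\frac{\sigma^2+2\sigma-3}{20}.\]
The function $\psi''=\frac1{10}-16(21-4\sigma)^{-2}$ is decreasing, and $\psi'(3)=b-\frac2{45}>0$. So $\psi$ is convex on an initial part of $[-1,3]$, and concave and increasing on the rest. Its maximum is therefore $\psi(-1)=\psi(3)=2h$.

Now let $\sigma<-1$. Then $|y_1y_2+y_1y_3+y_2y_3|=|y_1+y_2+y_3|<1$, so $v\leq25(3+2\sigma)$. The derivative of $\varphi(25(3+2\sigma),\sigma)$ on $(-\frac32,-1]$ is
\[\frac2{3+2\sigma}-\frac58+b+\frac{1+2\sigma}{20}>0.\]
Hence $\varphi(v,\sigma)<\varphi(25,-1)=2h$, which proves the claim.

Let $g=\int y\,d\mu$. Then $\int\sigma\,d\mu^3=3|g|^2$ and $\int\tau\,d\mu^3=3\int(\re\bar yg)^2d\mu\geq0$. Integrating \eqref{eq:threepoint} and using the assumption, we see that $g=0$ and that equality holds in \eqref{eq:threepoint} almost everywhere. So the support of $\mu$ has at most two points. Since $g=0$, these are antipodal and have equal masses.
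\end{proof}

\subsection{The largest coefficient}
Let $\|A_m\|_t$ be the maximum of $|A_m|$ on the torus $|y_1|=e^t$, $|y_2|=\dots=|y_m|=1$. Define
\[ V(z)=\frac14\log|z|+\frac18\log|z^2-16|+\frac14\log|z^2+4|,\qquad u(t)=\max_{|z|=e^t}V(z).\]

\begin{lemma}\label{lemma:ratio}
For $0<t<\log2$ we have
\[\limsup_{m\to\infty}\frac1{m^2}\log\frac{\|A_m\|_t}{\|A_m\|_0}\leq u(t)-u(0).\]
\end{lemma}
\begin{proof}
Evaluate $A_m$ at $y_j=(-1)^j\exp(\sqrt{-1}\,j/m^2)$. Then $|H|=3+O(1/m)$ on the triples of indices of equal parity, and $|H|=5+O(1/m)$ on the other triples. The remaining $O(m^2)$ factors are at least a constant times $m^{-2}$. With the maximum principle this gives
\begin{equation}\label{eq:lower}
\log\|A_m\|_t\geq\log\|A_m\|_0\geq\frac{m^3}{6}h-O(m^2\log m).
\end{equation}

For each $m$ choose a point where $\|A_m\|_t$ is attained. Let $y_2,\dots,y_m$ be its last coordinates, and let $\mu_m$ be their empirical probability measure. It is enough to prove the bound along any subsequence on which $\mu_m$ has a weak limit $\mu$. Apart from the factors $H(y_i,y_j,y_l)$ with $i,j,l\geq2$, the polynomial $A_m$ has $O(m^2)$ factors, and these are bounded above. So \eqref{eq:lower} implies $\int\max(\log|H|,-C)\,d\mu^3\geq h$ for every constant $C$. Let $C\to\infty$ and apply Lemma \ref{lemma:extremal}. After rotating all variables we may assume that $\mu=\frac12(\delta_1+\delta_{-1})$.

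Let $f_m(z)$ be the monic polynomial proportional to $A_m(z,y_2,\dots,y_m)$. By the choice of the $y_j$,
\begin{equation}\label{eq:cavity}
\frac{\|A_m\|_t}{\|A_m\|_0}\leq\frac{\max_{|z|=e^t}|f_m(z)|}{\max_{|z|=1}|f_m(z)|}.
\end{equation}
The roots of $f_m$ are uniformly bounded, and all but $O(m)$ of them are the roots of the quadratic polynomials $H(z,y_j,y_l)$. We have $H(z,\pm1,\pm1)=z(z\mp4)$ and $H(z,1,-1)=z^2+4$. So the counting measure of the roots, divided by $m^2$, converges weakly to
\[\nu=\frac14\delta_0+\frac18(\delta_4+\delta_{-4})+\frac14\big(\delta_{2\sqrt{-1}}+\delta_{-2\sqrt{-1}}\big),\]
and $V(z)=\int\log|z-\zeta|\,d\nu(\zeta)$.

The two circles in \eqref{eq:cavity} miss the support of $\nu$. On each of them, $m^{-2}\log\max|f_m|$ converges to $\max V$. Indeed, for the upper bound we truncate the kernel $\log|z-\zeta|$ from below. For the lower bound we average it over a short arc around a maximum point of $V$. Both operations give continuous kernels, to which the weak convergence applies. The lemma now follows from \eqref{eq:cavity}.
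\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
The lower bound follows from \eqref{eq:count}. Since $n(3,k)$ is nondecreasing in $k$, we may assume that $k=2m$.

On the circle $|z|=\rho$, write $\re z^2=\rho^2c$. Then
\[16V=4\log\rho+\log(256+\rho^4-32\rho^2c)+2\log(16+\rho^4+8\rho^2c).\]
For $\rho=1$ the derivative with respect to $c\in[-1,1]$ is at least $\frac{16}{25}-\frac{32}{225}>0$. So $u(t)=V(e^t)$ for small $t$, and
\[ u'(0)=\frac14-\frac1{60}+\frac1{10}=\frac13.\]

Let $\gamma y^\alpha$ be a term of $A_m$ with $|\gamma|$ maximal. Since $\deg A_m=O(m^3)$, there are $e^{O(m\log m)}$ terms, so $|\gamma|\geq e^{-O(m\log m)}\|A_m\|_0$. Cauchy's inequality gives $|\gamma|e^{t\alpha_1}\leq\|A_m\|_t$. As $|A_m|$ is symmetric, the same holds for every $\alpha_i$. By Lemma \ref{lemma:ratio},
\[\limsup_{m\to\infty}\frac{\max_i\alpha_i}{m^2}\leq\frac{u(t)-u(0)}{t},\]
and the right hand side tends to $\frac13$ as $t\to0$. Thus $P$ contains a monomial with all exponents at most $(\frac23+o(1))m^2=(\frac16+o(1))k^2$. We conclude by Proposition \ref{prop:criterion}.
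\end{proof}

\section{Further applications of the nonvanishing theorem}\label{sec:further}

Theorem \ref{thm:nonvanishing} uses no symmetry, so it also applies to the products of linear forms which occur in combinatorics.

\subsection{Hypergraph polynomials and permanents}
Anholcer et al.\ \cite{An} conjectured that the Alon--Tarsi number of a hypergraph polynomial is at most one more than twice the edge density rounded up. They proved this after a suitable permutation of the coefficients within the factors. Since $Q$ divides $P^2$, Theorem \ref{thm:nonvanishing} gives their conjecture in characteristic zero:

\begin{corollary}\label{cor:density}
Let $P$ be a product of nonzero linear forms over a field of characteristic zero. If at most $a|J|$ factors are supported on each set $J$ of variables, then $P$ contains a monomial with all exponents at most $\lceil2a\rceil$.
\end{corollary}

The following statement was conjectured by Kahn for arbitrary fields, see \cite{Yu}. Our method says nothing about positive characteristic.

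\begin{corollary}\label{cor:kahn}
Let $A$ be an invertible $m\times m$ matrix over a field of characteristic zero. Then the $m\times2m$ matrix $(A\ A)$ has an $m\times m$ submatrix with nonzero permanent.
\end{corollary}
\begin{proof}
Let $P$ be the product of the linear forms given by the rows of $A$. They are independent, so Corollary \ref{cor:density} applies with $a=1$. Thus $P$ contains some $x^\alpha$ with all $\alpha_i\leq2$. Its coefficient, multiplied by $\prod\alpha_i!$, is the permanent of the matrix in which the $i$-th column of $A$ is taken $\alpha_i$ times.
\end{proof}

\subsection{The list 1-2-3 conjecture}
The next result was conjectured in \cite{BGN}, where the polynomial below was introduced. The version with weights on the vertices is the $(1,3)$-conjecture of Wong and Zhu \cite{WZ}. Keusch \cite{Keusch} proved the case where every list is $\{1,2,3\}$. For arbitrary lists, the best earlier result known to us is that of Zhu \cite{Zhu}, which needs lists of size five.

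\begin{corollary}\label{cor:123}
Give each edge of a finite simple graph without isolated edges a list of three real numbers. Then weights can be chosen from the lists so that adjacent vertices have different sums of incident weights. The same holds if a prescribed real number is added to the sum at each vertex.
\end{corollary}
\begin{proof}
Take a variable $x_e$ for each edge. For $e=uv$ put
\[\lambda_e=\sum_{f\ni u}x_f-\sum_{f\ni v}x_f,\]
and let $P=\prod_e\lambda_e$. The form $\lambda_e$ involves exactly the variables in the nonempty set $N(e)$ of edges adjacent to $e$. So $Q$ divides $\prod_e\lambda_e^{c_e}$, where $c_e=\min(2,|N(e)|)$.

Let $J$ be a set of edges and let $X=\{e:N(e)\subset J\}$. An edge $e\in X\setminus J$ is adjacent to no $f\in X$, since otherwise $e\in N(f)\subset J$. So $X\setminus J$ is a matching, and all edges adjacent to it lie in $J\setminus X$. An edge is adjacent to at most two edges of a matching. Hence
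\[\sum_{e\in X}c_e\leq2|X\cap J|+\sum_{e\in X\setminus J}|N(e)|\leq2|X\cap J|+2|J\setminus X|=2|J|.\]
By Theorem \ref{thm:nonvanishing}, $P$ contains a monomial with all exponents at most 2. Adding constants to the forms $\lambda_e$ does not change the top degree part of their product. By Alon's Combinatorial Nullstellensatz \cite{Alon}, a polynomial which contains such a monomial in its top degree does not vanish identically on a product of three-element sets. This gives the required weights.
\end{proof}

\end{document}
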